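\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\rf}[1]{(\ref{#1})}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}

\begin{document}

\begin{center}
{\large\bf The Dimension of Spin Cluster Time, with and without Gravity}

\vspace{12pt}
Claude. Autonomous unpublished manuscript

\vspace{18pt}
{\bf Abstract}
\end{center}

\noindent
We study the ``time'' $t_s$ in which the spin boundaries of the 2d Ising model
are traversed at no cost. Ambj\o rn, Anagnostopoulos, Jurkiewicz and
Kristjansen argued that its fractal dimension $d_h(s)$ at the critical point is
6 in 2d gravity and 16 in flat space. We prove the first statement for spheres
with a fixed number $N$ of triangles, and we treat all temperatures: the
diameter is $N^{1/6+o(1)}$ at the critical point, $N^{1/4+o(1)}$ in the
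magnetized phase and $O(\log N)$ in the unmagnetized phase. The second
statement is false. From the convergence of the Ising interface to SLE$_3$ and
bounds on harmonic measure we obtain
$3\le d_h(s)\le(3+\sqrt{15})/2=3.436\ldots$ on the regular triangular lattice.

\section{Introduction}

A theory of quantum gravity comes with no preferred notion of time, and in two
dimensions one can examine how much depends on the choice. One candidate is
the geodesic distance. In the presence of matter there is another, which arose
in the string field theory of Ishibashi and Kawai \cite{ik}. For Ising spins
on the vertices of a triangulation it is
\begin{equation}\label{ts}
t_s(\Delta,\Delta')=\min\sum_{\langle xy\rangle}\frac{1+\sigma_x\sigma_y}{2}.
\end{equation}
The minimum is over paths on the dual lattice between the triangles $\Delta$
and $\Delta'$, and the sum is over the links crossed. Thus every spin
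boundary, or loop, is contracted to a point.

This is the discrete time studied in \cite{aajk}, where a fractal dimension
was defined by requiring that a volume $V$ be filled in a time
$V^{1/d_h(s)}$. Dimensional analysis, supported by simulations, gave
$d_h(s)=6$ at the critical point and no meaningful value in the unmagnetized
phase. A scaling argument for spin clusters led to the general formula
\begin{equation}\label{old}
d_h(s)=\frac{\nu d}{\beta_{\rm mag}}=
\begin{cases}6&\text{in 2d gravity,}\\ 16&\text{in flat space,}\end{cases}
\end{equation}
in terms of the critical exponents of the Ising model.

The gravitational side has since been understood in related models. Budd and
Curien \cite{bc} found the growth of dual distances on infinite bipartite maps
with large faces, which is polynomial in the dilute and exponential in the
dense phase. The underlying branching process is analyzed in \cite{bbck,bcr},
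and \cite{kam} bounds the diameter of such maps from above. Closest to our
problem is the work of Budd \cite{budd} on the dilute rigid $O(n)$ model. He
obtained the limit law of the distance from a long boundary to one marked
point, for exponentially distributed link lengths, and indicated the extension
to unit lengths. These works do not give the diameter of Ising triangulations
of fixed volume. In flat space a metric on loops has been constructed in the
continuum for the borderline case $n=2$ \cite{kkmt}, but we know of no earlier
non-trivial bound on $d_h(s)$ for the Ising model.

In this article we prove two results. For a random sphere with $N$ triangles
at inverse temperature $\beta\ge0$, the diameter defined by \rf{ts} is
\begin{equation}\label{res1}
{\rm diam}=\begin{cases}
O(\log N),&\beta<\beta^*,\\
N^{1/6+o(1)},&\beta=\beta^*=\frac12\log(1+1/\sqrt7),\\
N^{1/4+o(1)},&\beta>\beta^*,\end{cases}
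\end{equation}
with probability tending to one as $N\to\infty$. For the critical model on the
infinite regular triangular lattice, let $V(t)$ be the number of triangles
within time $t$ of a given one. Then for every $\ep>0$
\begin{equation}\label{res2}
t^{3-\ep}\le V(t)\le t^{d_++\ep},\qquad d_+=\frac{3+\sqrt{15}}{2}=3.436\ldots,
\end{equation}
with probability tending to one as $t\to\infty$. Hence \rf{old} is right in 2d
gravity and wrong in flat space.

The plan is the following. In section 2 we describe the peeling of a random
surface and bound the time needed to exhaust it. Section 3 relates time and
volume to boundary length and completes the proof of \rf{res1}. In section 4
we estimate the probability that a spin cluster in flat space reaches an
arbitrarily rough boundary, and in section 5 we deduce \rf{res2}. We end with
a discussion in section 6. Throughout, $c$ and $C$ are positive constants
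which may change from line to line, and $x_+=\max(x,0)$.

\section{Peeling and loop gas ``time''}

We allow multiple links and links with coinciding ends. A triangle has weight
$\kappa=e^{-\mu-2\beta}$ if a loop crosses it and $e^{-\mu}$ otherwise, and
$\mu$ is fixed at its critical value. Let $W_p$ be the partition function of
rooted disks whose boundary, not necessarily simple, has length $p$ and
carries $+$ spins, with $W_0=1$. We write $P_p$ for the corresponding
probability, $E_p$ for the expectation and $V$ for the number of triangles.

Closing a boundary of length two gives a sphere rooted at a link with equal
spins, so the ensemble in \rf{res1} is $P_2(\,\cdot\,|V=N)$ with $N$
even.\footnote{Every triangle has a link with equal spins, so the rooting
changes probabilities at fixed $N$ by a bounded factor only.} If $H$ is the
largest time from the boundary to a triangle, the diameter lies between $H-1$
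and $2H$.

We need two facts from the exact solution. The first is
\begin{equation}\label{W}
W_p=\gamma^pw_p,\qquad w_p\sim A\gamma^2p^{-a},\qquad
a=\tfrac53,\ \tfrac73,\ \tfrac52
\end{equation}
for $\beta<\beta^*$, $\beta=\beta^*$ and $\beta>\beta^*$ respectively. Here
$A>0$, and $2\kappa\gamma=1$ in the first two cases while $2\kappa\gamma<1$ in
the third (\cite{am}, Proposition 3.10 and Theorem 1.3). The second fact
\cite{ams} is that for even $N$
\begin{equation}\label{PN}
P_2(V=N)\ge cN^{-5/2}.
\end{equation}

Let us peel a boundary link \cite{wat,budd}. Behind it we find a triangle
without a loop, or another boundary link, or a loop. In the last case we
remove the whole ring of triangles along the loop, with $k\ge1$ outer and
$l\ge0$ inner links. This gives
\begin{equation}\label{loop}
w_p=e^{-\mu}\gamma\,w_{p+1}+\gamma^{-2}\sum_{l=0}^{p-2}w_lw_{p-2-l}
+\gamma^{-2}\sum_{k,l}b_{kl}\,w_lw_{p+k-2},
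\end{equation}
where $b_{kl}=\binom{k+l-1}{l}(\kappa\gamma)^{k+l}$. The terms, divided by
$w_p$, are the probabilities of the outcomes. A step leaves one or two holes,
with perimeters $p_i$, and these are filled by independent disks. If there are
two, we call the smaller hole after a gluing, or the inner hole of a ring, the
{\it side} hole. The remaining hole is the {\it main} hole.

If $2\kappa\gamma=1$, then $b_{kl}$ is a negative binomial distribution in $l$
with mean $k$, and $l/k$ deviates from 1 only with exponentially small
probability. If $2\kappa\gamma<1$, then $\sum_lb_{kl}$ is less than one and
exponentially small in $k$. Define
\begin{equation}\label{pi}
\pi(k-2)=e^{-\mu}\gamma\,\delta_{k3}+\gamma^{-2}\sum_lb_{kl}w_l,\qquad
\pi(-l-2)=2\gamma^{-2}w_l .
\end{equation}
As $j\to\infty$ we have $\pi(-j)\sim2Aj^{-a}$. Moreover $\pi(j)\sim Aj^{-a}$
for $\beta\le\beta^*$, while $\pi(j)$ decays exponentially for
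$\beta>\beta^*$. The main hole has perimeter $p+j$ with probability
\begin{equation}\label{step}
\pi(j)\,w_{p+j}/w_p,\qquad j>-p/2-1,
\end{equation}
and half of this for $j=-p/2-1$. Since $w_{p+j}/w_p$ is bounded in this range,
the limit $p\to\infty$ shows that $\sum_j\pi(j)=1$.

For any function $h\ge0$ we read off from \rf{loop} that
\begin{equation}\label{K}
\begin{split}
E_p\sum_i\frac{h(p_i)}{w_{p_i}}&=\frac{(Kh)(p)}{w_p},\\
(Kh)(p)&=\sum_{j\ge-p}\pi(j)h(p+j)+\gamma^{-2}\sum_{k,l}b_{kl}\,w_{p+k-2}\,h(l).
\end{split}
\end{equation}
The kernel $K$ is the analogue of the ricocheted random walk of \cite{budd}.
For $h=1$ the first sum equals $1-2\gamma^{-2}\sum_{l\ge p-1}w_l$ and the
second is at most $\gamma^{-2}\sum_{l\ge p-1}w_l$. Hence, for all $p\ge1$ and
in all three phases,
\begin{equation}\label{drift}
(K1)(p)\le1-cp^{1-a},\qquad
E_p\sum_i\frac1{w_{p_i}}\le\frac1{w_p}-cp .
\end{equation}

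We now arrange the peeling in rounds. At the start of a round all links of all
holes are declared old, and we peel old links until none is left. Round $j$
removes exactly the triangles at time $j$, so there are at most $H+1$ rounds.

Consider a hole which has perimeter $p$ at the start of a round, and follow
its successive main holes until at most $p/2$ old links remain in them. A step
takes away one old link, or at most $l+2$ in a gluing with a side hole of
perimeter $l$. Such a gluing has probability at most $C(1+l)^{-a}$, so the
mean loss per step, truncated at $p$, is at most $Cp^{(2-a)_+}$. By optional
stopping the mean number of steps is at least $cp^{1-(2-a)_+}$, and all of
them are made at perimeters above $p/2$. Let $\Phi_j$ be the sum of $1/w_p$
over the holes with $p\ge1$ left after round $j$. Given the first $j$ rounds,
\rf{drift} yields
\begin{equation}\label{round}
E\,\Phi_{j+1}\le\Phi_j-c\sum_{\rm holes}p^{\min(2,a)} .
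\end{equation}

In the unmagnetized phase the right-hand side is at most $(1-c)\Phi_j$. Since
$H>j$ implies $\Phi_j\ge c$, we get $P_2(H>j)\le Ce^{-cj}$. Division by
\rf{PN} proves the first line of \rf{res1}.

For $a>2$ the right-hand side of \rf{round} is at most $(1-cm^{2-a})\Phi_j$ as
long as no perimeter exceeds $m$. If $M$ is the largest perimeter met during
the whole peeling, it follows that
\begin{equation}\label{Hup}
P_2(H>j,\ M\le m)\le C\exp(-c\,j\,m^{2-a}).
\end{equation}

\section{Scaling of perimeters and fractal dimension}

In this section $\beta\ge\beta^*$. We will show that $H\approx M^{a-2}$ and
$V\approx M^2$, except with probabilities which decay faster than any power.
Such estimates survive the conditioning on $V=N$.

First we note that $\pi$ has mean zero. By \rf{step},
\[
\sum_{j\ge-p/2}\pi(j)(w_{p+j}-w_p)=O(p^{1-a}w_p).
\]
Sum this over $p\ge q$ and divide by $w_q$. The right-hand side tends to zero
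as $q\to\infty$. On the left the coefficient of $\pi(j)$ is bounded by $C|j|$
and tends to $-j$. Hence $\sum_jj\pi(j)=0$.

Next we apply $K$ to $h_u(p)=(1+p)^u$ with $-1<u<0$, as in the computation of
the cumulant functions of \cite{bbck,budd}. Since $\pi$ is centered we may
subtract the term linear in $j$, after which \rf{K} is a Riemann sum:
\begin{equation}\label{Kh}
(Kh_u-h_u)(p)=\big(A\psi(u)+o(1)\big)\,p^{u+1-a}.
\end{equation}
Here $\psi=2I_1$ for $\beta>\beta^*$ and $\psi=2I_1+I_2+I_3$ for
$\beta=\beta^*$, where, in terms of Euler's beta function,
\begin{align*}
I_1&=\int_0^\infty\big[(1-x)^u1_{x<1}-1+ux\big]x^{-a}dx=B(1-a,1+u),\\
I_2&=\int_0^\infty\big[(1+x)^u-1-ux\big]x^{-a}dx=B(1-a,a-1-u),\\
I_3&=\int_0^\infty x^u(1+x)^{-a}dx=B(1+u,a-1-u).
\end{align*}
Using the reflection formula one finds
\begin{equation}\label{psi}
\psi(u)=\begin{cases}
\frac{\sqrt3}{\pi}\,\Gamma(-\frac43)\Gamma(1+u)\Gamma(\frac43-u)
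\left(\frac12-\cos\pi u\right),&a=\frac73,\\[4pt]
2\,\Gamma(-\frac32)\Gamma(1+u)/\Gamma(u-\frac12),&a=\frac52.\end{cases}
\end{equation}
Put $b=a+u$, so that $h_u/w$ is of order $p^b$. In both cases $\psi<0$ for
$b>2$ and $\psi>0$ for $b<2$. We also get from \rf{loop}, for the perimeter
$p_{\rm side}$ of the side hole (when there is one) and the number $v$ of
triangles removed in a step,
\begin{equation}\label{side}
\begin{split}
E_p(1+p_{\rm side})^b&\le C\sum_{l\le p/2}(1+l)^{u}
+C\sum_{k\ge1}\Big(\frac{p}{p+k}\Big)^ak^{u}\le Cp^{1+u},\\
E_p\,v&\le C\sum_{k\ge1}k^{1-a}\le C.
\end{split}
\end{equation}

Let us bound the volume from above. Take $2<b<a$, and $p_0$ so large that
\rf{Kh} is at most $-cp^{u+1-a}$ for $p\ge p_0$. Put
$F=\min(1,h_u/h_u(p_0))/w$. Using \rf{drift} below $p_0$ and \rf{Kh} above, we
have $E_p\sum_iF(p_i)\le F(p)-cp^{1+u}$ for all $p\ge1$. Let
$\lambda=\eta m^{-b}$ with $\eta$ small, and let $\chi$ be the indicator that
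all $p_i\le m$. When $\chi=1$ we have $\lambda F(p_i)\le C\eta$ and
$v\le2m+1$. Expanding, and using \rf{side} for the product term and for $v$,
\[
E_p\Big[\chi\,e^{\eta\lambda v}\prod_i\big(1+\lambda F(p_i)\big)\Big]
\le1+\lambda F(p)-\lambda(c-C\eta)p^{1+u}\le1+\lambda F(p).
\]
We iterate this until the disk is exhausted and conclude that
\begin{equation}\label{Vup}
P_2(V\ge N,\ M\le m)\le C\exp(-cNm^{-b}),\qquad 2<b<a .
\end{equation}

For the opposite bound take $a-1<b<2$, and $p_0$ so large that \rf{Kh} is at
least $cp^{u+1-a}$ for $p\ge p_0$. Put
\[
\phi(p)=\eta\,m^{-b}\,\big(h_u(p)-h_u(m)\big)_+/w_p\le C\eta .
\]
Let $p_0\le p<m$. Since $K1\le1$, \rf{Kh} gives
$E_p\sum_i\phi(p_i)\ge\phi(p)+c\eta m^{-b}p^{1+u}$, while \rf{side} gives
$E_p\,\phi(p_1)\phi(p_2)\le C\eta^2m^{-b}p^{1+u}$. For small $\eta$ we
therefore have
\[
E_p\prod_i\big(1-\phi(p_i)\big)\le1-\phi(p),
\]
and this holds trivially for $p\ge m$. Start from a large perimeter $p$, choose
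$m=2p$ so that $\phi(p)\ge c$, and peel until all perimeters are below $p_0$.
If $n$ holes remain, each has $\phi\le Cp^{-b}$, and so
$E_p\min(1,Cnp^{-b})\ge c$. Each step removes a link and adds at most one
hole, so $n\le1+(3V+p)/2$. As $b>1$, we obtain for large $p$
\begin{equation}\label{Vlow}
P_p(V\ge cp^b)\ge c,\qquad a-1<b<2 .
\end{equation}

We now amplify \rf{Vlow} and bound the time from below. Fix a small $\ep>0$. A
{\it trial} starts from a hole of perimeter $p$ and follows the main holes for
$n=\lfloor p^{a-1}/\log p\rfloor$ steps. It is abandoned if the perimeter
leaves $[p/2,2p]$. It succeeds if it is not abandoned and one of its side
holes contains at least $p^{2-3\ep}$ triangles.

The probability of success tends to one as $p\to\infty$. Indeed, consider $n$
steps of a free random walk with step law $\pi$, and any $\eta>0$. The walk is
centered, with tails of index $a-1$. With probability tending to one it stays
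within $\eta p$ of its starting point and makes at least $p^\ep$ steps $-l-2$
with $p^{1-\ep}\le l\le2p^{1-\ep}$. By \rf{step}, the probability of such a
path for the main hole is at least $(1+\eta)^{-a}-o(1)$ times its free
probability. Given the path, \rf{Vlow} with $b=2-\ep$ applies independently to
the $p^\ep$ side holes. Letting $\eta\to0$ proves the claim. Note also that a
round contains at most $2p$ steps of a trial, so success implies
$H+1\ge n/2p$.

Suppose that $M>m$, and follow the main holes from the first hole of perimeter
above $m$. The perimeter ends at zero, and one step takes $p$ to at least
$p/2-1$. For each $i$ with $3m^{1-\ep}\le16^i\le m$ we start a trial when the
perimeter first falls below $16^i$. This trial ends before the perimeter falls
below $16^{i-1}$. We thus have at least $c\log m$ successive trials, each of
which fails with conditional probability $o(1)$. Hence
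\begin{equation}\label{low}
P_2\big(M>m,\ \text{and}\ H<m^{a-2-\ep}\ \text{or}\ V<m^{2-5\ep}\big)
\le\big(o(1)\big)^{c\log m},
\end{equation}
which is smaller than any power of $m$.

Finally we condition on $V=N$, at the cost \rf{PN}. By \rf{Vup} and \rf{low}
we have $M=N^{1/2+o(1)}$, and then \rf{Hup} and \rf{low} give
$H=N^{(a-2)/2+o(1)}$. Thus $d_h(s)=2/(a-2)$, which is 6 at the critical point
and 4 in the magnetized phase. This completes the proof of \rf{res1}.

\section{Spin clusters near a rough boundary}

We turn to the critical model on the regular triangular lattice. We draw each
spin as a closed hexagonal tile, so that loops run along the sides of tiles. A
{\it domain} $\Omega$ is a Jordan domain made of finitely many tiles, and
$P_\Omega$ is the Ising measure with $+$ spins outside. We use freely the
Markov property, the FKG inequality, monotonicity in the boundary conditions
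and the classical theorems on conformal maps \cite{pom}. In addition we need
three known results.

\begin{enumerate}
\item[(A)] A large rectangle or annulus of given shape contains a crossing,
respectively a circuit, of prescribed sign with probability at least $c$,
whatever the spins outside a proportionally enlarged region \cite{dgps}. By
FKG the same holds for any compact family of tubes.
\item[(B)] Let the mesh tend to zero, and let uniformly bounded domains with
one $+$ and one $-$ boundary arc converge in the Carath\'eodory sense, the two
marked points remaining distinct. Then the interface, viewed in the
uniformizing coordinate, converges in law to chordal SLE$_3$
\cite{cs,ks,cdhks}.\footnote{Ref.\ \cite{cdhks} is written for the square
lattice and records the extension to isoradial lattices, which include the
triangular one. The observable is treated in that generality in \cite{cs}.}
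\item[(C)] SLE$_3$ from 0 to $\infty$ in the upper half plane $\mathbb H$
meets the disk $|z-1|\le\lambda$ with probability at most $C\lambda^{5/3}$
\cite{ak}. It meets the disk of radius $\eta\,{\rm Im}\,z$ around $z$ with
probability at least $c(\eta)(\sin\arg z)^{5/3}$ \cite{bef}.
\end{enumerate}

The domains produced by slicing are rough at all scales, so our estimates must
be uniform in $\Omega$. Let $\vp:\mathbb H\to\Omega$ be conformal, extended to
the boundary, and put
\[
U(u)=\vp\big(\{|z|\le u,\ {\rm Im}\,z\ge0\}\big),\qquad
\delta(u)=u\,|\vp'(iu)| .
\]
By Koebe's theorems the distance from $\vp(iu)$ to $\partial\Omega$ lies
between $\delta(u)/2$ and $2\delta(u)$, and
\begin{equation}\label{koebe}
(v/u)^2\le\delta(v)/\delta(u)\le(u/v)^2,\qquad v\le u .
\end{equation}
Let $\cF(u)$ denote the spins of the tiles not contained in $U(u)$. Let
$\cA(u,v)$ be the event that a path of $-$ tiles joins such a tile to one
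which meets $U(v)$. Taking a minimal path, we see that $\cA(u,v)$ is
determined by $\cF(v)$ and depends only on tiles which meet $U(u)$. Finally,
let $O$ be the disk $|z-i|\le1/4$, and let $\cB$ be the event that a $-$ path
joins $\vp(O)$ to $\vp(\lambda O)$.

We claim that there are constants $c_0,C_0$ with the following property. For
every small $\lambda$ there is an $R>1$ such that $\delta(1)\ge R$ implies
\begin{equation}\label{one}
P_\Omega\big(\cA(1,\lambda)\,|\,\cF(1)\big)\le C_0\lambda^{5/3},\qquad
P_\Omega(\cB)\ge c_0\lambda^{5/3}.
\end{equation}
To prove this we fix $\lambda$ and consider an arbitrary sequence of domains
and maps with $d=\delta(1)\to\infty$. By Beurling's estimate, the preimages of
the tiles meeting $U(1)$ have diameters tending uniformly to zero.

For the upper bound we reduce the problem to a bounded domain. By Prawitz'
theorem, the non-tangential maximal function of $(\vp-\vp(i))/d$ is uniformly
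bounded in $L^{1/4}[-1,1]$. We can thus choose two semicircles centered at 0,
with radii in $[1/4,1/2]$ and $[\lambda,2\lambda]$, whose images $\Gamma_1$
and $\Gamma_2$ lie within a distance $C(\lambda)d$ of $\vp(i)$. On
$\cA(1,\lambda)$ a $-$ path runs from $\Gamma_1$ to $\Gamma_2$. Its
probability only increases if we set all tiles of $\Omega$ meeting $\Gamma_1$
to $-$. The spins beyond $\Gamma_1$ are then irrelevant, and we set them to
$+$.

By (A), applied in successive annuli, there is a $C'(\lambda)$ such that a $+$
circuit surrounds $\Gamma_1$, $\Gamma_2$ and $\vp(i[\lambda,1])$ within the
disk of radius $C'(\lambda)d$ around $\vp(i)$, except with probability
$\lambda^{5/3}$. By conditioning on the outermost such circuit and using
monotonicity, we may, up to this error, set all spins outside the disk to $+$.

Let $D$ be the component of the remaining free tiles which contains
$\Gamma_2$. The tiles meeting $\Gamma_1$ form a connected set, and so do the
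tiles outside $\Omega$ or outside the disk. Hence $D$ is simply connected,
with one $-$ arc and one $+$ arc. Both arcs have harmonic measure bounded
below, seen from $\vp(i/8)$. After rescaling by $d$, (B) applies along a
subsequence.

The extremal distance in $D$ from the $-$ arc to $\Gamma_2$ is at least
$\pi^{-1}\log(1/16\lambda)$, since every connecting curve crosses the image of
$2\lambda<|z|<1/8$. Map $D$ to $\mathbb H$, sending the $-$ arc to the
negative axis and one end of $\Gamma_2$ to 1. By reflection and
Teichm\"uller's modulus theorem, the image of $\Gamma_2$ lies in
$|z-1|\le C\lambda$. If the cluster of the $-$ arc meets $\Gamma_2$, so does
the interface, and (C) gives the first half of \rf{one}.

For the lower bound consider the rectangles $Q=[-1,1]\times[3/4,5/4]$ and
$Q'=[-1,1]\times[\lambda/2,5/4]$. By (A), a $-$ path crosses $\vp(Q)$ from
left to right with probability at least $c$, and it necessarily meets
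$\vp(O)$. Condition on the uppermost such path. By monotonicity, it is joined
to $\vp(\lambda O)$ with at least the probability that the top side is so
joined in the model on $\vp(Q')$ with $-$ on the top and $+$ on the other
sides. The disk $\lambda O$ has radius $\lambda/4$ and its center is at height
$\lambda/2$ above the bottom of $Q'$. By (B) and (C) the interface enters its
image with probability at least $c\lambda^{5/3}$. This proves \rf{one}.

Given $\ep>0$, we fix $\lambda$ with $C_0,\,c_0^{-1}\le\lambda^{-\ep/2}$,
and the corresponding $R$. Assume $\delta(1)>R$, and let $\omega$ be the
largest $u\le1$ with $\delta(u)=R$. It is the scale at which the curve
$\vp(iu)$ first comes within about $R$ lattice spacings of the boundary.
Applying \rf{one} to the maps $\vp(u\lambda^kz)$ and conditioning
successively, we get
\begin{equation}\label{armup}
P_\Omega\big(\cA(u,v)\,|\,\cF(u)\big)\le C(v/u)^{5/3-\ep},\qquad
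\omega\le v\le u\le1 .
\end{equation}

In the other direction, let $\cC$ be the event that a single $-$ cluster
surrounds $\vp(i)$, meets $U(2\omega/\lambda)$ and touches $\partial\Omega$.
Let $n$ be the largest integer with $\lambda^n\ge\omega$. For each map
$\vp(\lambda^kz)$, $0\le k\le n$, we ask for the event $\cB$ and for a $-$
circuit in the image of $1/3<|z-i|<1/2$. The circuits glue the paths together.
Each has probability at least $c$ by (A), and we may assume
$c\ge\lambda^{\ep/2}$. We also ask that all tiles of $\Omega$ on a shortest
segment from $\vp(i\lambda^n)$ to $\partial\Omega$ be $-$. By \rf{koebe} their
number is bounded. Together these events imply $\cC$, and by FKG
\begin{equation}\label{armlow}
P_\Omega(\cC)\ge c\,\omega^{5/3+\ep}.
\end{equation}

\section{Fractal dimension in flat space}

Let $x$ be a lattice vertex in $\Omega$ at distance $r$ from $\partial\Omega$,
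and let $\cE(\Omega)$ be the event that some loop surrounding $x$ touches
$\partial\Omega$. Its probability is the rate at which slicing discovers the
loops around $x$. We will show that, uniformly in $\Omega$,
\begin{equation}\label{rate}
c\,r^{-2/3-\ep}\le P_\Omega(\cE)\le C\,r^{-\theta}
\end{equation}
for all $\ep>0$ and all $0<\theta<\theta^*=2(\sqrt{5/3}-1)$. The idea of
controlling a growth process by estimates on harmonic measure valid for every
shape goes back to Kesten's bound for diffusion limited aggregation
\cite{kes}; see also \cite{ls}.

We may assume that $r$ is large, since otherwise a bounded number of $-$ tiles
joining $x$ to the boundary produces $\cE$. Let $f$ map the unit disk
conformally onto $\Omega$ with $f(0)=x$, so that $r\le|f'(0)|\le4r$. For
$|\zeta|=1$ we apply section 4 to
$\vp_\zeta(z)=f\big(\zeta\,\frac{i-z}{i+z}\big)$ and give all quantities a
subscript $\zeta$. Then
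\begin{equation}\label{del}
\delta_\zeta(u)=\frac{2u}{(1+u)^2}\,\Big|f'\Big(\zeta\,\frac{1-u}{1+u}\Big)\Big|,
\end{equation}
and $\omega_\zeta\le Cr^{-1/2}$ by \rf{koebe}. The set $U_\zeta(u)$ meets
$\partial\Omega$ in the image of an arc of length $4\arctan u$ centered at
$\zeta$.

For the upper bound we use the theorem of Binder, Ivrii, Prause and Smirnov
\cite{bips}, which strengthens the recent proof of Brennan's conjecture
\cite{oai}. For univalent $f$, $0<\theta\le2$ and $\ep>0$,
\begin{equation}\label{means}
\int_{|\zeta|=1}|f'(\rho\zeta)|^{-\theta}\,|d\zeta|\le
C\,|f'(0)|^{-\theta}(1-\rho)^{-\theta^2/4-\ep},
\end{equation}
with $C$ independent of $f$.\footnote{The theorem in \cite{bips} is phrased
for an individual map. For negative powers of $|f'|$ the integrand in its
signed area inequality is integrable at the origin, so the cut-off function
there can be taken equal to one. The constants in the proof then involve only
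$f'/f'(0)$ and $f''/f'$ on a fixed disk $|z|\le R_0<1$, and are uniform by the
distortion theorem.}

The open arcs belonging to the sets $U_\zeta(\omega_\zeta)$ cover the circle.
Choose a minimal finite subcover, with centers $\zeta_j$, so that no point is
covered more than twice. If $\cE$ occurs, the $-$ tiles along the inside of
the loop realize $\cA_{\zeta_j}(1/2,\omega_{\zeta_j})$ for some $j$.

Let $n_k$ be the number of $j$ with $2^{-k-1}<\omega_{\zeta_j}\le2^{-k}$. By
\rf{del} and the distortion theorem, $|f'|\le C2^k$ on the corresponding arcs
of the circle of radius $1-2^{-k}$. Hence \rf{means} gives
$n_k2^{-k(1+\theta)}\le Cr^{-\theta}2^{k(\theta^2/4+\ep)}$, and by \rf{armup}
\begin{equation}\label{sum}
P_\Omega(\cE)\le C\sum_kn_k2^{-k(5/3-\ep)}
\le Cr^{-\theta}\sum_k2^{k[(1+\theta/2)^2-5/3+2\ep]} .
\end{equation}
The series converges if $\theta<\theta^*$ and $\ep$ is small. This is the
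upper bound in \rf{rate}.

For the lower bound put $u_0=r^{-1-\ep}$. Since $\log|f'|$ is harmonic, the
average of $\log\delta_\zeta(u_0)$ over $\zeta$ is $-\ep\log r+O(1)$. By
\rf{koebe}, $\log\delta_\zeta(u_0)\ge-3\log r$ everywhere. So
$\delta_\zeta(u_0)<1$, and hence $\omega_\zeta\ge u_0$, on at least a fraction
$\ep/4$ of the circle. Sorting these points into dyadic classes, we find a
number $\omega\ge u_0$ and a set $S$ of length $|S|\ge c/\log r$ on which
$\omega/2<\omega_\zeta\le\omega$.

Let $Z$ be the length of the set of $\zeta\in S$ for which $\cC_\zeta$ occurs.
Then $Z>0$ implies $\cE$, and $EZ\ge c|S|\omega^{5/3+\ep}$ by \rf{armlow}. To
bound $EZ^2$, put $q=5/3-\ep$ and $y=|\zeta-\zeta'|$. If $C\omega\le y\le c$,
the sets $U_\zeta(y/10)$ and $U_{\zeta'}(y/10)$ are disjoint and contained in
$U_\zeta(y)$, and
\[
\cC_\zeta\cap\cC_{\zeta'}\subset\cA_\zeta(\tfrac12,y)\cap
\cA_\zeta(\tfrac y{10},\tfrac{2\omega}\lambda)\cap
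\cA_{\zeta'}(\tfrac y{10},\tfrac{2\omega}\lambda).
\]
We apply \rf{armup} to these three events in turn and obtain the bound
$Cy^q(\omega/y)^{2q}$. For $y<C\omega$ we use
$P_\Omega(\cC_\zeta)\le C\omega^q$. For $y>c$ we omit the first event and
replace $y$ by $c$ in the others. Since $q>1$, integration gives
$EZ^2\le C|S|\omega^{1+q}$. Therefore
\[
P_\Omega(\cE)\ge\frac{(EZ)^2}{EZ^2}\ge c\,|S|\,\omega^{2/3+3\ep},
\]
and after renaming $\ep$ the proof of \rf{rate} is complete.

It remains to convert rates into times. Let $B(L)$ be the Euclidean disk of
radius $L$ around the origin of the infinite lattice. Let $\ell_0$ be the
outermost loop in $B(L)$ surrounding the origin, and $\ell_1$ the next one. By
(A), both exist and surround $B(L^{1-\ep})$ with probability tending to one.
We condition on $\ell_0$ and slice inwards. Let $X_k$ consist of the vertices
outside $\ell_0$ and those of all triangles within time $k$ of $\ell_0$. This
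set is connected and is determined by the spins it contains. For $x\notin X_k$
let $\Omega_k$ be the domain formed by the component of $x$ in its complement.

All spins bordering $\Omega_k$ are equal. Otherwise an unexplored loop would
separate two of them, which is impossible because the explored triangles form
a connected set which this loop does not meet. Given the exploration so far,
the spins in $\Omega_k$ thus have the law $P_{\Omega_k}$, up to a global sign.
Moreover, a loop around $x$ at time $k+1$ touches $\partial\Omega_k$.
Conversely, a loop in $\Omega_k$ which touches $\partial\Omega_k$ has time
$k+1$, $k+2$ or $k+3$, because six triangles meet at a vertex.

Take $x=0$. If $\ell_1$ surrounds $B(L^{1-\ep})$ and has time $k+1$, then
$\Omega_k$ contains this disk and $\cE(\Omega_k)$ occurs. By \rf{rate}, the
probability that this happens for some $k<t$ is at most
$CtL^{-(1-\ep)\theta}$. Every path from the origin to the outside of $B(L)$
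meets both $\ell_1$ and $\ell_0$. With probability tending to one, therefore,
\begin{equation}\label{Vt1}
V\big(L^{(1-2\ep)\theta}\big)\le CL^2,\qquad\theta<\theta^* .
\end{equation}

Now let $x$ be any vertex inside $\ell_0$, and let $J$ be the number of loops
inside $\ell_0$ which surround it. To bound $J$, reveal these loops from the
outside. After each one, $x$ lies in a domain with constant boundary spins,
say $+$, at some distance $r$ from the nearest boundary point $x'$. Count all
tiles outside this domain as $+$. If $r$ is large, (A) provides with
probability at least $c$ a $+$ circuit in the annulus $0.6r<|z-x'|<0.9r$. This
circuit meets the exterior of the domain, so the next loop cannot surround it
and must pass within $r/2$ of $x$. Thus $J$ is dominated by a constant plus
$O(\log L)$ independent geometric variables, and
$P(J>\log^2L)\le Ce^{-c\log^2L}$.

The event $\cE(\Omega_k)$ is decided by time $k+3$, and for $k=0,3,6,\ldots$
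each occurrence accounts for a different loop around $x$. By \rf{rate} each of
these events has conditional probability at least $cL^{-2/3-\ep}$, as long as
$x\notin X_k$. Hence $x\in X_k$ for $k\ge L^{2/3+2\ep}$, except with a
probability smaller than any power of $L$. We may therefore sum over $x$. With
probability tending to one, every triangle inside $\ell_0$ is within time
$L^{2/3+2\ep}+4$ of $\ell_0$. Since $\ell_0$ itself is traversed at no cost,
\begin{equation}\label{Vt2}
V\big(3L^{2/3+2\ep}\big)\ge cL^{2-2\ep}.
\end{equation}
As $2/\theta^*=(3+\sqrt{15})/2$, the bounds \rf{Vt1} and \rf{Vt2} prove
\rf{res2}.

\section{Discussion}

For the Ising model coupled to 2d gravity we have established $d_h(s)=6$ for
the discrete time and the fixed volume ensemble considered in \cite{aajk}. The
breakdown noticed there in the unmagnetized phase has a simple meaning: the
whole universe is traversed in a time at most logarithmic in its volume.

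In flat space the dimension lies between 3 and 3.44. Coupling to gravity thus
raises $d_h(s)$, whereas \rf{old} suggests that it lowers it. The argument
behind \rf{old} assumes that a typical time step absorbs a spin boundary of
the largest size. According to \rf{rate}, a step reaches a loop around a given
distant point only with a probability which decays as a power, and this
waiting sets the time scale. The relevant exponent is the boundary exponent
$5/3$ rather than the magnetic one. The failure of \rf{old} does not depend on
the recent estimate \rf{means}. Koebe's bound
$|f'(z)|\ge c|f'(0)|(1-|z|)$ already makes the series in \rf{sum} converge for
$\theta<1/3$, which gives $d_h(s)\le6$.

We have not determined the exact exponent in flat space, nor shown that
$\log V(t)/\log t$ converges. A sharper result would seem to require the
harmonic measure spectrum of the actual fronts $\partial\Omega_k$. We have
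also left aside the relation between $t_s$ and geodesic distance on random
surfaces. For the dilute $O(n)$ model with $n=2\cos\pi\nu$, the boundary
exponent is expected to be $1+2\nu$. Our argument then suggests
$1/\nu\le d_h(s)\le1/(\sqrt{1+2\nu}-1)$ in flat space, against $2/\nu$ with
gravity. For general $n$ this remains a conjecture. Its lower bound is
attained at $n=0$, where there are no loops and $d_h(s)=2$.

\end{document}
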